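# Turull's refinement of the McKay conjecture: a reduction theorem and the defining characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruhstorfer and Johansson proved the inductive McKay–Navarro condition for the simple groups of Lie type in their defining characteristic $p$. For all these groups we prove a stronger condition, which also controls Schur indices over $\mathbb Q_p$, blocks, and degrees modulo $p$. We show that this condition reduces Turull's refinement of the McKay conjecture to simple groups. Hence Turull's conjecture holds for every finite group whose non-abelian composition factors of order divisible by $p$ are of Lie type in characteristic $p$. We also obtain the inductive Alperin–McKay–Navarro condition in defining characteristic.

## 1. Introduction

Fix a prime $p$. Let $K=\mathbb Q_p$, let $E$ be an algebraic closure of $K$, let $\mathfrak p$ be the maximal ideal of its valuation ring, and let $\mathcal G=\mathrm{Gal}(E/K)$. Characters take values in $E$, and $\mathcal G$ acts on them as Navarro's group $\mathcal H$ does.

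For a finite group $G$ we write $P$ for a Sylow $p$-subgroup, $N=N_G(P)$ and $\Gamma=\mathrm{Aut}(G)_P$. The simple groups of Lie type in characteristic $p$ include the *four derived groups*: $\mathsf B_2(2)'$, $\mathsf G_2(2)'$, ${}^2\mathsf F_4(2)'$ for $p=2$, and ${}^2\mathsf G_2(3)'$ for $p=3$.

Cabanes and Späth [CS] completed the proof that there is a bijection $\mathrm{Irr}_{p'}(G)\to\mathrm{Irr}_{p'}(N)$, $\chi\mapsto\chi'$. Consider the following further properties.

- **(T1)** The bijection is $\Gamma\times\mathcal G$-equivariant. In particular $K(\chi)=K(\chi')$.
- **(T2)** $\chi$ and $\chi'$ define the same class in the Brauer group of $K(\chi)$. In particular they have the same Schur index over $\mathbb Q_p$.
- **(T3)** $\chi(1)\equiv\pm\chi'(1)\pmod p$ and $\mathrm{bl}(\chi')^G=\mathrm{bl}(\chi)$.
- **(T4)** Whenever $G$ is normal in a finite group $A$, the block relation of $\mathcal H$-triples (recalled in Section 2) holds:
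$$(A_{\chi^{\mathcal H}},G,\chi)_{\mathcal H}\ \ge_b\ (N_A(P)_{\chi^{\mathcal H}},N,\chi')_{\mathcal H}.$$

### Previous results

Navarro [N04] conjectured that a $\mathcal G$-equivariant bijection exists. Navarro, Späth and Vallejo [NSV] reduced this to the inductive McKay–Navarro condition on simple groups. With local subgroup $N$, that condition consists of (T1) and the weaker form $\ge_c$ of (T4). It was proved in defining characteristic by Ruhstorfer [Ru] and Johansson [Jo], building on work of Maslowski and Späth [S12]. Ruhstorfer and Schaeffer Fry [RS] completed it for $p=2$.

Späth [S13] treated blocks without Galois automorphisms. Chen [Ch] recently reduced the blockwise form of Navarro's conjecture to an inductive Alperin–McKay–Navarro condition. In defining characteristic, [Ch] verifies it for ${}^2\mathsf B_2(2^{2m+1})$ with $m\ge2$ and ${}^2\mathsf G_2(3^{2m+1})$ with $m\ge1$.

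Turull [T1] conjectured that some $\mathcal G$-equivariant bijection preserves Schur indices over $\mathbb Q_p$ and degrees up to sign modulo $p$. He proved this for special linear groups in defining characteristic [T1] and, in blockwise form, for $p$-solvable groups [T3]. It is also known for some blocks with abelian defect groups; see [KL] and the introduction of [Ch]. The inductive conditions above do not involve Schur indices, and I know of no earlier reduction theorem for Turull's conjecture.

### New results

We introduce *Turull bimodules* (Definition 2.2). Such a bimodule is a $\Gamma$-equivariant Morita equivalence between the $p'$-degree parts of $\mathbb Q_pG$ and $\mathbb Q_pN$, subject to a congruence on traces. It gives a single bijection with all of (T1)–(T4).

**Theorem A.** *Let $S$ be a simple group of Lie type in characteristic $p$. Every perfect central extension $G$ of $S$ has a Turull bimodule, and hence a bijection satisfying (T1)–(T4). Moreover, the blockwise form of Turull's conjecture holds for every $p$-block of $G$, and $S$ satisfies the inductive Alperin–McKay–Navarro condition of [Ch] for $p$.*

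Say that a simple group satisfies the *inductive Turull condition* if its universal $p'$-covering group has a Turull bimodule.

**Theorem B.** *Let $G$ be a finite group. Suppose that the inductive Turull condition holds for every non-abelian simple group of order divisible by $p$ that is a composition factor of a subgroup of $p'$-index in $G$. Then $G$ has a Turull bimodule. In particular, Turull's conjecture holds for $G$.*

**Theorem C.** *Let $G$ be a finite group whose non-abelian composition factors of order divisible by $p$ are all of Lie type in characteristic $p$. Then there is a bijection $\mathrm{Irr}_{p'}(G)\to\mathrm{Irr}_{p'}(N)$ satisfying (T1)–(T4).*

The Schur indices involved need not be $1$. For example, the two characters of degree $4$ of $\mathrm{SL}_2(9)$ have Schur index $2$ over $\mathbb Q_3$.

Theorem A uses the theorem of Ruhstorfer and Johansson as an input. That theorem yields a module whose character has values in $\mathbb Q_p$, and the new problem is to find such a module defined over $\mathbb Q_p$. Theorems B and C concern characters of $p'$-degree, and therefore only blocks of maximal defect.

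The induction in Theorem B follows the pattern of [IMN], [NSV] and [Ro]. The bimodule constructions are in the spirit of Marcus's graded equivalences [Mc], and the trace congruence is modelled on [NS, Theorem 4.4]. The use of endo-permutation modules in Lemma 3.4 goes back to Dade and to Turull [T2]. Gelfand–Graev characters were used for Schur indices by Gow and Ohmori, and for inductive conditions in [S12] and [Ru]. From [Ch] we use only definitions.

## 2. Links and Turull bimodules

Write $c_g$ for the automorphism $x\mapsto gxg^{-1}$. For $\chi\in\mathrm{Irr}(G)$, let $V_\chi$ be an $EG$-module affording $\chi$ and let $e_\chi$ be its central idempotent.

An element $s=(\gamma,\sigma)$ of $\mathrm{Aut}(G)\times\mathcal G$ acts on $EG$ by $\sum\lambda_gg\mapsto\sum\sigma(\lambda_g)\gamma(g)$. It acts on characters by $s(e_\chi)=e_{s\chi}$. A $\sigma$-semilinear bijection $a$ of an $EG$-module *implements* $s$ if $aga^{-1}=s(g)$ for all $g\in G$. If $s$ fixes $\chi$, it is implemented on $V_\chi$, uniquely up to a scalar. An action is *continuous* if all stabilizers are open.

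**Definition 2.1.** Let $H\le G$, and let $\Sigma\le\mathrm{Aut}(G)\times\mathcal G$ be a closed subgroup stabilizing $H$. Let $\mathcal X\subseteq\mathrm{Irr}_{p'}(G)$ and $\mathcal Y\subseteq\mathrm{Irr}_{p'}(H)$. A *$\Sigma$-link* between $\mathcal X$ and $\mathcal Y$ is an $(EG,EH)$-bimodule $X$ with a continuous additive action of $\Sigma$ such that:

- **(L1)** $X=\bigoplus_{\chi\in\mathcal X}X_\chi$ with $X_\chi\cong\mathrm{Hom}_E(V_{\chi'},V_\chi)$, for a bijection $\mathcal X\to\mathcal Y$, $\chi\mapsto\chi'$.
- **(L2)** $s(uxv)=s(u)s(x)s(v)$ for $s\in\Sigma$, $u\in EG$, $x\in X$, $v\in EH$.
- **(L3)** $c_h(x)=hxh^{-1}$ whenever $h\in H$ and $c_h\in\Sigma$.

The bijection is then $\Sigma$-equivariant. By (L3), it preserves central characters on $Z(G)\cap H$. Each $s\in\Sigma_\chi$ acts on $X_\chi$ as $f\mapsto afb^{-1}$, where $a$ and $b$ implement $s$. We say that $s$ *acts by* $(a,b)$.

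If $\gamma\in\Sigma_\chi\cap\mathrm{Aut}(G)$, we can choose $a$ and $b$ of finite order. The pair is then unique up to a common root of unity. We call the link *congruent at* $\gamma\in\Sigma\cap\mathrm{Aut}(G)$ if, for every $\gamma$-fixed $\chi\in\mathcal X$, there is a sign $\varepsilon$ such that such a pair satisfies
$$\chi(1)\equiv\varepsilon\chi'(1),\qquad \mathrm{tr}\,a\equiv\varepsilon\,\mathrm{tr}\,b\pmod{\mathfrak p}.$$
An operator of finite order has the same trace modulo $\mathfrak p$ as its $p'$-part. So congruence at the $p'$-part of $\gamma$ implies congruence at $\gamma$.

**Definition 2.2.** A *Turull bimodule* for $G$ is a $(\Gamma\times\mathcal G)$-link between $\mathrm{Irr}_{p'}(G)$ and $\mathrm{Irr}_{p'}(N)$ that is congruent at every element of $C_\Gamma(P)$.

If $\Sigma$ merely maps to $\mathrm{Aut}(G)\times\mathcal G$, a $\Sigma$-link means a link for its image. We use two elementary operations.

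*Composition.* Links for $H\le G$ and $H_1\le H$ compose by the tensor product over $EH$, with diagonal action. This preserves congruence at $\gamma$.

*Transport.* Let $\Sigma=\Gamma\times\mathcal G$ stabilize $H\ge N$, and let $\Sigma_1$ be an open subgroup containing $c(N)$. Let $X_1$ be a $\Sigma_1$-link between $\mathcal X_1$ and $\mathcal Y_1$. Suppose that the sets $s\mathcal X_1$, for $s\in\Sigma/\Sigma_1$, are pairwise disjoint, and likewise the sets $s\mathcal Y_1$. Then $\mathbb Z\Sigma\otimes_{\mathbb Z\Sigma_1}X_1$, with
$$u(s\otimes x)v=s\otimes s^{-1}(u)\,x\,s^{-1}(v),$$
is a $\Sigma$-link between the two unions.

We now recall the relations between $\mathcal H$-triples. Let $G\trianglelefteq A$, and let $\chi\mapsto\chi'$ satisfy (T1). The relation $\ge_c$ of [NSV, Definition 1.5] asks for projective representations $\mathcal P$ of $A_\chi$ and $\mathcal P'$ of $N_A(P)_\chi$ over $\mathbb Q^{\mathrm{ab}}$, associated with $\chi$ and $\chi'$, such that:

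- **(P1)** Their factor sets take values in roots of unity and agree on $N_A(P)_\chi$.
- **(P2)** Each element of $C_A(G)$ acts by the same scalar in both.
- **(P3)** For $s\in(N_A(P)\times\mathcal G)_\chi$, the functions defined by $\mathcal P^s\sim\mu_s\mathcal P$ and $\mathcal P'^s\sim\mu'_s\mathcal P'$ agree on $N_A(P)_\chi$.

Here $P$ is a defect group of the blocks of both $\chi$ and $\chi'$. The relation $\ge_b$ of [Ch] asks in addition:

- **(P4)** Let $G\le J\le A_\chi$ and $\rho=\mathrm{tr}(\mathcal P\otimes\mathcal Q)\in\mathrm{Irr}(J\mid\chi)$, where $\mathcal Q$ is a projective representation of $J/G$. Then the character $\rho'=\mathrm{tr}(\mathcal P'\otimes\mathcal Q)$ of $N_J(P)$ satisfies $\mathrm{bl}(\rho')^J=\mathrm{bl}(\rho)$.

**Proposition 2.3.** *The bijection of a Turull bimodule $X$ satisfies (T1)–(T4).*

*Proof.* Property (T1) and the degree congruence are immediate.

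Put $F=K(\chi)=K(\chi')$. By Galois descent, the fixed points of $\mathrm{Gal}(E/F)$ on $X_\chi$ form a module of dimension $\chi(1)\chi'(1)$ for $FGe_\chi\otimes_F(FNe_{\chi'})^{\mathrm{op}}$. This algebra is central simple of degree $\chi(1)\chi'(1)$, so it is split. This proves (T2).

For (T4), choose $\mathcal P$ over $\mathbb Q^{\mathrm{ab}}$ with factor set in roots of unity [NSV, Corollary 1.2]. For $y\in N_A(P)_\chi$, define $\mathcal P'(y)$ by requiring that $c_y$ act on $X_\chi$ by $(\mathcal P(y),\mathcal P'(y))$. By (L3), $\mathcal P'$ is associated with $\chi'$. Properties (P1) and (P2) hold because $y\mapsto c_y$ is a homomorphism that is trivial on $C_A(G)$. As $\mathcal P'$ comes from a representation of a finite central extension, it can be written over $\mathbb Q^{\mathrm{ab}}$.

Let $s=(c_h,\sigma)$, with $h\in N_A(P)$, fix $\chi$ and act by $(a,b)$. There are scalars $\mu(y),\mu'(y)$ with
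$$a\mathcal P(y)a^{-1}=\mu(y)\mathcal P(hyh^{-1}),\qquad b\mathcal P'(y)b^{-1}=\mu'(y)\mathcal P'(hyh^{-1}).$$
The identity $sc_ys^{-1}=c_{hyh^{-1}}$ on $X_\chi$ gives $\mu=\mu'$. This is (P3).

For (P4), write $\mathcal Q$ over the valuation ring. Let $\mathcal K$ be the $G$-class of some $y\in J$, and put $\mathcal K_0=\mathcal K\cap C_J(P)$. Then $|\mathcal K|\equiv|\mathcal K_0|\pmod p$. By Sylow's theorem, $\mathcal K_0$ is empty or a single $N$-class.

By Schur's lemma, $\sum_{x\in\mathcal K}\mathcal P(x)$ is the scalar $|\mathcal K|\,\mathrm{tr}\,\mathcal P(y)/\chi(1)$. If $\mathcal K_0$ is empty, this lies in $\mathfrak p$. Otherwise take $y\in\mathcal K_0$; congruence at $c_y$ shows that it is congruent to the scalar $\sum_{x\in\mathcal K_0}\mathcal P'(x)$. Now $\mathcal Q$ is constant on $\mathcal K$. Summing over the $G$-classes in a class $\mathcal C$ of $J$, we obtain for the central characters
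$$\omega_\rho(\mathcal C^+)\equiv\omega_{\rho'}\big((\mathcal C\cap C_J(P))^+\big)\pmod{\mathfrak p},$$
where $+$ denotes the sum of the elements. By [N98, Theorem 4.14], this is (P4). The case $J=G$ completes (T3). ∎

## 3. The reduction theorem

**Lemma 3.1.** *Let $\Sigma=\Gamma\times\mathcal G$. Let $L$ be characteristic in $G$, let $H\ge N$ be $\Gamma$-stable, and put $M=L\cap H$. Let $\Theta$ and $\Theta'$ be the sets of $P$-invariant members of $\mathrm{Irr}_{p'}(L)$ and $\mathrm{Irr}_{p'}(M)$. Suppose that we have*

1. *a $\Sigma$-equivariant bijection $\Theta\to\Theta'$, $\theta\mapsto\theta'$, with $H_\theta=H_{\theta'}$;*
2. *for each $\theta$, a $\Sigma_\theta$-link $Y_\theta$ between $\mathrm{Irr}_{p'}(G_\theta\mid\theta)$ and $\mathrm{Irr}_{p'}(H_\theta\mid\theta')$, congruent on $C_\Gamma(P)_\theta$.*

*Then there is a $\Sigma$-link between $\mathrm{Irr}_{p'}(G)$ and $\mathrm{Irr}_{p'}(H)$, congruent on $C_\Gamma(P)$.*

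*Proof.* Each member of $\mathrm{Irr}_{p'}(G)$ lies over exactly one $N$-orbit in $\Theta$ [N18, Lemma 9.3]. The same holds for $H$ and $\Theta'$. By the Clifford correspondence,
$$EG\otimes_{EG_\theta}Y_\theta\otimes_{EH_\theta}EH$$
satisfies (L1) for $\mathrm{Irr}_{p'}(G\mid\theta)$ and $\mathrm{Irr}_{p'}(H\mid\theta')$.

Let $\Sigma_\theta$ act on it diagonally and $N$ by conjugation. This is an action of $N\rtimes\Sigma_\theta$. By (L3), the actions of $n$ and $c_n$ agree for $n\in N_\theta$. So we obtain a link for $c(N)\Sigma_\theta$, which is the stabilizer of the $N$-orbit of $\theta$. Transport it to $\Sigma$, and sum over representatives of the $\Sigma$-orbits on $\Theta$. This gives a link $X$.

For every $\theta\in\Theta$, the link $e_\theta Xe_{\theta'}$ is a $\Sigma$-translate of one of the given links. It is therefore congruent on $C_\Gamma(P)_\theta$.

Let $\gamma\in C_\Gamma(P)$ fix $\chi$ and act by $(a,b)$, both of finite order. The operator $a$ commutes with $P$ and permutes the $L$-isotypic components of $V_\chi$. Nontrivial $P$-orbits of components contribute zero to its trace modulo $\mathfrak p$. The same holds for $b$. Hence
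$$\mathrm{tr}\,a\equiv\sum_\theta\mathrm{tr}(a\mid e_\theta V_\chi),\qquad \mathrm{tr}\,b\equiv\sum_\theta\mathrm{tr}(b\mid e_{\theta'}V_{\chi'}),$$
where $\theta$ runs over the $\gamma$-fixed members of $\Theta$ under $\chi$. Corresponding terms are congruent up to a sign determined by $\dim e_\theta V_\chi$ and $\dim e_{\theta'}V_{\chi'}$. These dimensions do not depend on $\theta$. Taking $\gamma=1$ gives the degree congruence with the same sign. ∎

**Lemma 3.2.** *Let $L\trianglelefteq G$, and let $\theta\in\mathrm{Irr}_{p'}(L)$ be $G$-invariant. Let $\Sigma\le\Gamma\times\mathcal G$ be closed and stabilize $L$ and $\theta$. There is a finite central extension $\widehat G$ of $G/L$ with the following property. If $\widehat G$ has a Turull bimodule, then there is a $\Sigma$-link between $\mathrm{Irr}_{p'}(G\mid\theta)$ and $\mathrm{Irr}_{p'}(LN\mid\theta)$, congruent on $\Sigma\cap C_\Gamma(P)$.*

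*Proof.* Put $R=ELe_\theta$. Then $EGe_\theta=R\otimes_EC$, where $C$ is the centralizer of $R$. Moreover $C=\bigoplus_{x\in G/L}C_x$, and each $C_x$ is spanned by a unit.

Let $\widehat G$ be the group of homogeneous units whose left multiplication on $C$ has determinant $1$. It is a central extension of $G/L$ by the group $Z_0$ of $|G:L|$-th roots of unity. The action of $\Sigma$ on $C$ preserves $\widehat G$. If $\nu:Z_0\to E^\times$ is the inclusion, the natural map $E\widehat Ge_\nu\to C$ is a $\Sigma$-equivariant isomorphism.

The preimage of $PL/L$ has a unique Sylow $p$-subgroup $\widehat P$. It is $\Sigma$-stable, and its normalizer is the preimage of $LN/L$. Let $\widehat X$ be a Turull bimodule for $\widehat G$, and put
$$X=R\otimes_Ee_\nu\widehat X,$$
with diagonal action. Since $e_\nu\widehat X=\widehat Xe_\nu$, conditions (L1) and (L2) hold.

For $n\in N$, write $ne_\theta=r\otimes\hat n$ with $\hat n\in N_{\widehat G}(\widehat P)$. Then $c_n$ acts on $R$ as $c_r$ and on $\widehat G$ as $c_{\hat n}$. This gives (L3).

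Let $\gamma\in\Sigma\cap C_\Gamma(P)$ have $p'$-order. It centralizes $Z_0$ and $\widehat PZ_0/Z_0$, hence $\widehat P$. It acts on $R$ by conjugation with an element $r$ of finite order. If it acts on a summand of $e_\nu\widehat X$ by $(a,b)$, it acts on the corresponding summand of $X$ by $(r\otimes a,r\otimes b)$. Congruence follows. ∎

**Lemma 3.3.** *Let $G=LH$ with $L\trianglelefteq G$, and put $M=L\cap H$. Let $\Sigma\le\mathrm{Aut}(G)\times\mathcal G$ be closed and stabilize $L$ and $H$. Let $Y$ be a link between $\{\theta\}\subseteq\mathrm{Irr}_{p'}(L)$ and $\{\theta'\}\subseteq\mathrm{Irr}_{p'}(M)$, for a group containing the restrictions to $L$ of $\Sigma$ and $c(H)$. Then there is a $\Sigma$-link between $\mathrm{Irr}_{p'}(G\mid\theta)$ and $\mathrm{Irr}_{p'}(H\mid\theta')$. It is congruent at $\gamma$ whenever $Y$ is congruent at $\gamma|_L$.*

*Proof.* Put $X=EG\otimes_{EL}Y$, with
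$$(g\otimes y)h=gh\otimes c_h^{-1}(y),\qquad s(g\otimes y)=s(g)\otimes s(y).$$
These are well defined by (L2) for $Y$, and substitution gives (L2) and (L3) for $X$. By (L3) for $Y$, we have $X\cong Y\otimes_{EM}EH$ as a right module.

Let $\mathcal P'$ be a projective representation of $H$ associated with $\theta'$. Define $\mathcal P(h)$ so that $c_h$ acts on $Y$ by $(\mathcal P(h),\mathcal P'(h))$. By (L3), $\mathcal P(lh)=l\mathcal P(h)$ defines a projective representation of $G$ associated with $\theta$. It has the same factor set on $G/L=H/M$.

The simple $EH$-modules over $\theta'$ have the form $W=V_{\theta'}\otimes W_0$, with action $\mathcal P'\otimes\mathcal Q$. For such a module,
$$X\otimes_{EH}W=Y\otimes_{EM}W=V_\theta\otimes W_0,$$
with action $\mathcal P\otimes\mathcal Q$. By Clifford theory, this is a bijection onto the simple modules over $\theta$. Keeping only the summands with $p\nmid\dim W_0$, we get (L1).

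Suppose that $\gamma$ fixes the character of $W$ and acts on $Y$ by $(a,b)$, both of finite order. It is implemented on $W$ by some $b\otimes r$ with $r$ of finite order. It then acts on the corresponding summand of $X$ by $(a\otimes r,b\otimes r)$. Congruence follows. ∎

For the next lemma we recall two sets of facts. Let $k=\overline{\mathbb F}_p$ and let $Q$ be a $p$-group.

First, direct summands of permutation $kQ$-modules are permutation modules. On these modules the Brauer quotient $Y\mapsto Y(Q)$ commutes with tensor products and with $\mathrm{End}_k$, and $\dim Y(Q)\equiv\dim Y\pmod p$. See [Th, §§27–28].

Second, let $Q$ be abelian. For $R<Q$, let $\Omega_R$ be the augmentation ideal of $k[Q/R]$, and let negative tensor powers mean powers of the dual. Dade's classification [Da] says the following. If $V$ is an endo-permutation $kQ$-module with a summand of vertex $Q$, there is a unique family of integers $(n_R)$ such that:

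- $n_R=0$ if $|Q:R|=2$, and $n_R\in\{0,1\}$ if $Q/R$ is cyclic;
- for $V_0=\bigotimes_R\Omega_R^{\otimes n_R}$, the module $V\otimes V_0^*$ is a permutation module with a trivial summand.

Note that $\dim V_0\equiv\pm1\pmod p$. Also $\mathrm{End}_k(V_0)(Q)=k$, because $\mathrm{End}_k(\Omega_R)$ is the sum of $k$ and a free $k[Q/R]$-module.

**Lemma 3.4.** *Let $L$ be a $p'$-group, $Q\le\mathrm{Aut}(L)$ an abelian $p$-group, $M=C_L(Q)$ and $\Sigma=N_{\mathrm{Aut}(L)}(Q)\times\mathcal G$. Let $\theta\in\mathrm{Irr}(L)$ be $Q$-invariant, with Glauberman correspondent $\theta'\in\mathrm{Irr}(M)$. There is a $\Sigma_\theta$-link between $\{\theta\}$ and $\{\theta'\}$, congruent at every automorphism in $\Sigma_\theta$ that centralizes $Q$.*

*Proof.* Let $\mathcal O$ be the valuation ring of the maximal unramified extension of $K$, so that $\mathcal O/p\mathcal O=k$. The Glauberman correspondence is characterized by $\mathrm{Br}_Q(\bar e_\theta)=\bar e_{\theta'}$. In particular, it is $\Sigma$-equivariant.

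*The action over $k$.* Write $kL\bar e_\theta=\mathrm{End}_k(V)$. Since $k^\times$ is uniquely $p$-divisible, the action of $Q$ on this algebra lifts uniquely to $V$. This makes $V$ an endo-permutation module of $p'$-dimension. Take $V_0$ as above and put $Y=V\otimes V_0^*$. Then
$$\mathrm{End}_k(Y(Q))=\mathrm{End}_k(V)(Q)=kM\bar e_{\theta'}.$$
So $V'=Y(Q)$ is the simple $kM$-module belonging to $\theta'$.

Let $s\in\Sigma_\theta$, and let $a$ implement $s$ on $V$. By uniqueness of the lift, $axa^{-1}=s(x)$ for $x\in Q$. The modules $\Omega_R$ are defined over $\mathbb F_p$, so uniqueness in Dade's theorem gives $n_{s(R)}=n_R$. Hence $\Sigma_\theta$ acts semilinearly on $V_0$, through its action on $k$ and the natural maps $\Omega_R\to\Omega_{s(R)}$. Automorphisms of $L$ that centralize $Q$ act trivially on $V_0$.

The map $a\otimes s$ on $Y$ induces a map $b$ on $V'$ that implements $s$. Rescaling $a$ rescales $b$ by the same factor. So $f\mapsto afb^{-1}$ depends only on $s$, and it defines an action of $\Sigma_\theta$ on $X_k=\mathrm{Hom}_k(V',V)$ satisfying (L2). For $s=c_m$ with $m\in M$, the choice $a=m$ gives $b=m$. Thus (L3) holds.

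*Lifting.* Let $X_{\mathcal O}$ be the corresponding bimodule over $\mathcal O$. Its rank $d=\theta(1)\theta'(1)$ is prime to $p$. Let $\mathcal E_{\mathcal O}$ be the group of pairs $(s,t)$, where $s\in\Sigma_\theta$ and $t$ is an additive bijection of $X_{\mathcal O}$ satisfying (L2) for $s$. Define $\mathcal E_k$ in the same way. These groups are extensions of $\Sigma_\theta$ by $\mathcal O^\times$ and by $k^\times$.

Fix a basis of $X_{\mathcal O}$. The pairs for which the matrix of $t$ has as determinant a root of unity of $p'$-order form a subgroup. It maps isomorphically onto $\mathcal E_k$, because the $d$-th power map is bijective on $1+p\mathcal O$. It also contains the conjugations by elements of $M$. So the action on $X_k$ lifts to $X_{\mathcal O}$, preserving (L2) and (L3). All the data are defined over a finite extension of $K$, so the action is continuous. Now extend scalars to $E$.

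*Congruence.* Let $\gamma\in\Sigma_\theta\cap\mathrm{Aut}(L)$ have $p'$-order and centralize $Q$. It acts on $X_{\mathcal O}$ by a pair of operators of $p'$-order, whose reductions $a,b$ are related as above. The eigenspaces of $a\otimes1$ on $Y$ are permutation $kQ$-modules. Their Brauer quotients are the eigenspaces of $b$. Hence $\mathrm{tr}\,b=(\dim V_0)\,\mathrm{tr}\,a$ in $k$. The sign $\dim V_0=\pm1$ in $k$ does not depend on $\gamma$. ∎

**Lemma 3.5.** *Let $S$ be non-abelian simple of order divisible by $p$, and suppose that it satisfies the inductive Turull condition. Then every perfect group $L$ with $L/Z(L)\cong S^m$ has a Turull bimodule.*

*Proof.* Let $Q\in\mathrm{Syl}_p(L)$. By transfer, $Z(L)_p\le Q'$. So $Z(L)_p$ lies in the kernel of every $p'$-degree irreducible character of $L$ or $N_L(Q)$. By inflation we may assume $Z(L)_p=1$.

Then $L=G^m/Z_0$, where $G$ is the universal $p'$-covering group of $S$ and $Z_0$ is a central $p'$-subgroup. Take $Q$ to be the image of $P^m$. Automorphisms of $L$ lift uniquely to $G^m$. Those that stabilize or centralize $Q$ lift to automorphisms that stabilize or centralize $P^m$.

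Let $X$ be a Turull bimodule for $G$. The group $\mathrm{Aut}(G^m)_{P^m}=\Gamma\wr\mathfrak S_m$ acts naturally on $X^{\otimes m}$, and $\mathcal G$ acts diagonally. The centralizer of $P^m$ is $C_\Gamma(P)^m$, so the congruences multiply. Thus $X^{\otimes m}$ is a Turull bimodule for $G^m$. Its summand on which $Z_0$ acts trivially is one for $L$. ∎

**Proof of Theorem B.** The hypothesis passes to subgroups of $p'$-index, to quotients and to central extensions. We argue by induction on $|G:Z|$, where $Z=Z(G)$.

If $N=G$, take $X=\bigoplus_{p\nmid\chi(1)}EGe_\chi$. So assume $N<G$. It suffices to find a $\Gamma$-stable subgroup $N\le H<G$ and a $(\Gamma\times\mathcal G)$-link between $\mathrm{Irr}_{p'}(G)$ and $\mathrm{Irr}_{p'}(H)$ that is congruent on $C_\Gamma(P)$. Indeed, $H$ has a Turull bimodule by induction, and we can compose.

Let $L$ be minimal among the characteristic subgroups of $G$ that properly contain $Z$. For each $P$-invariant $\theta\in\mathrm{Irr}_{p'}(L)$, apply Lemma 3.2 to $G_\theta$. The resulting group satisfies
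$$|\widehat G:Z(\widehat G)|\le|G:L|<|G:Z|,$$
so it has a Turull bimodule. Lemma 3.1, with $\theta'=\theta$, now gives the required link for $H=LN$. We may therefore assume $G=LN$.

The group $L/Z$ is characteristically simple. It is not a $p$-group, since otherwise $L\le PZ\le N$. Two cases remain.

*Case 1: $L/Z$ is a $p'$-group.* Then $L=L_0\times Z_p$ with $L_0=O_{p'}(L)$, and $G=L_0N$. The subgroup $P_0=C_P(L_0)$ is normal in $G$, so $P_0<P$. Define $Q$ by $Q/P_0=Z(P/P_0)$. It induces a nontrivial abelian group of automorphisms of $L_0$, and $N_{L_0}(Q)=C_{L_0}(Q)<L_0$. We use the Glauberman correspondence and the links of Lemma 3.4.

*Case 2: $L/Z\cong S^m$, with $S$ non-abelian simple of order divisible by $p$.* Put $L_0=[L,L]$ and $Q=P\cap L_0$. Then $L_0$ is perfect, $G=L_0N$ and $N_{L_0}(Q)<L_0$. We use the bijection and the summands of the Turull bimodule for $L_0$ given by Lemma 3.5.

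In both cases $H=N_G(Q)$ is a proper $\Gamma$-stable subgroup containing $N$. The correspondence $\theta\mapsto\theta'$ is equivariant under $\Gamma\times\mathcal G$ and under $H$. So it restricts to a bijection of $P$-invariant characters, with $H_\theta=H_{\theta'}$ and $G_\theta=L_0H_\theta$. Apply Lemma 3.3 to each $G_\theta$, and then Lemma 3.1 to $L_0$ and $H$. This gives the required link. ∎

## 4. The input in defining characteristic

In Sections 4–6, $S$ is simple of Lie type in characteristic $p$, $G$ is its universal $p'$-covering group, and $\Sigma=\Gamma\times\mathcal G$. We use the following theorem. Both cited papers take the Sylow normalizer as the local subgroup.

**Theorem 4.1** (Ruhstorfer [Ru], Johansson [Jo]). *There is a $\Sigma$-equivariant bijection $\mathrm{Irr}_{p'}(G)\to\mathrm{Irr}_{p'}(N)$, $\chi\mapsto\chi'$, such that (P1)–(P3) hold for $A=G\rtimes\Gamma$.*

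The theorem is usually stated for the full covering group. This makes no difference: the automorphism groups agree, and the $p$-part of the centre lies in the kernel of all characters involved.

Put $\Delta=(G\times N)\rtimes\Gamma$ and $\Delta_\chi=(G\times N)\rtimes\Gamma_\chi$. A $\Gamma$-link is an $E\Delta$-module, where $(g,n)x=gxn^{-1}$.

**Lemma 4.2.** *This bijection is afforded by a $\Gamma$-link $X$ whose character, as a $\Delta$-module, has values in $K$.*

*Proof.* Let $\chi$ represent a $\Sigma$-orbit. Let $\gamma\in\Gamma_\chi$ act on $X_\chi=\mathrm{Hom}(V_{\chi'},V_\chi)$ by $(\mathcal P(\gamma),\mathcal P'(\gamma))$. By (P1), this makes $X_\chi$ a $\Delta_\chi$-module; let $\eta_\chi$ be its character.

Applying (P2) to $n^{-1}c_n\in C_A(G)$, for $n\in N$, gives (L3). Condition (P3) says that $\eta_\chi$ is $\Sigma_\chi$-invariant. So we may define $\eta_{s\chi}=s\eta_\chi$ for $s\in\Sigma$. Let $X$ afford $\sum\mathrm{Ind}_{\Delta_\chi}^\Delta\eta_\chi$, where $\chi$ now runs over representatives of the $\Gamma$-orbits. This character is $\mathcal G$-invariant. ∎

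The group $C_\Gamma(P)$ is a $p$-group. Apart from the four derived groups, this is [GLS, Theorem 2.6.5(e)]. For those four, $\mathrm{Out}(S)$ is a $p$-group and a Sylow $p$-subgroup of $S$ contains its centralizer [At]. We conclude:

**(∗)** *A $\Sigma$-link between $\mathrm{Irr}_{p'}(G)$ and $\mathrm{Irr}_{p'}(N)$ is a Turull bimodule as soon as corresponding degrees agree up to sign modulo $p$. For $p\le3$ this is automatic.*

## 5. Odd characteristic

Let $p$ be odd and $S\ne\mathsf G_2(3),{}^2\mathsf G_2(3)'$. Then $G=\mathbf G^F$, with $\mathbf G$ simple and simply connected and $F$ a Steinberg endomorphism. We have $P=U$ and $N=B=U\rtimes T$, a Borel subgroup. Let $\widetilde T\le\mathrm{Aut}(G)$ be induced by the $F$-fixed points of the corresponding torus of the adjoint group.

We use the following standard facts; see [GLS, §2.5], [Ho, Lemma 7] and [Ca, §8.1].

- We have $\Gamma=c(U)\rtimes\Gamma_0$, where $\Gamma_0$ is generated by $\widetilde T$ and the field and graph automorphisms.
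- The group $\widetilde T$ is an abelian normal $p'$-subgroup of $\Gamma_0$. It contains $c(T)$ and centralizes $T$.
- We have $U/U'=\prod_{i\in I}U_i$, where $I$ is the set of $F$-orbits of simple roots. The group $\Gamma_0$ permutes the $U_i$, and $\widetilde T$ stabilizes each of them.
- The *support* of a linear character of $U$ is the set of $i$ such that it is nontrivial on $U_i$. The group $\widetilde T$ acts regularly on the characters with support $I$. Hence it is transitive on those with any given support.

Fix $\xi$ with support $I$. For $J\subseteq I$, let $\xi_J$ agree with $\xi$ on $U_i$ for $i\in J$ and be trivial on the other $U_i$. Let $\Lambda$ be the stabilizer of $\xi$ in $\Gamma_0\times\mathcal G$. Then
$$\Gamma_0\times\mathcal G=\widetilde T\rtimes\Lambda,$$
and $\Lambda$ permutes the $\xi_J$. Let $\widetilde T_J$ be the stabilizer of $\xi_J$ in $\widetilde T$; it is the stabilizer of every character with support $J$. Put $T_J=\{h\in T:c_h\in\widetilde T_J\}$.

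By Clifford theory, every $\psi\in\mathrm{Irr}_{p'}(B)$ has the form $\mathrm{Ind}_{UT_J}^B(\lambda\nu)$, where $\lambda$ is a linear character of $U$ with support $J$ and $\nu\in\mathrm{Irr}(T_J)$. The pair $(J,\nu)$ is constant on $\widetilde T$-orbits. Let $\mathcal Y_0$ be the set of $\psi$ lying over some $\xi_J$.

**Lemma 5.1.** *The set $\mathcal Y_0$ is a $\Lambda$-stable set of representatives for the $\widetilde T$-orbits on $\mathrm{Irr}_{p'}(B)$. For $\psi$ as above:*

1. *$T_J$ acts on $V_\psi$ by the scalars $\nu$;*
2. *$h$ and $\tau(h)$ act identically on $V_\psi$, for $h\in B$ and $\tau\in\widetilde T_J$;*
3. *$\widetilde T_\psi=c(T)\widetilde T_J$ and $|\widetilde T:\widetilde T_\psi|\,\psi(1)\equiv\pm1\pmod p$.*

*Proof.* The only member of $\mathcal Y_0$ in the orbit of $\psi$ is $\mathrm{Ind}(\xi_J\nu)$. Part 1 holds because $T$ is abelian. Part 2 holds because $\tau$ centralizes $T$ and fixes every constituent of $\psi|_U$.

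These constituents form one $T$-orbit, which gives $\widetilde T_\psi=c(T)\widetilde T_J$. Finally,
$$|\widetilde T:\widetilde T_\psi|\,\psi(1)=|\widetilde T:\widetilde T_J|=\prod_{i\in J}(|U_i|-1).\qquad∎$$

Let $\mathsf D$ denote Alvis–Curtis duality, and put
$$\mathcal X_0=\{\chi\in\mathrm{Irr}(G):\langle\mathsf D\chi,\mathrm{Ind}_U^G\xi\rangle\ne0\}.$$

**Lemma 5.2.** *The set $\mathcal X_0$ is a $\Lambda$-stable set of representatives for the $\widetilde T$-orbits on $\mathrm{Irr}_{p'}(G)$. For $\chi\in\mathcal X_0$ we have $\langle\mathsf D\chi,\mathrm{Ind}_U^G\xi\rangle=\pm1$ and $|\widetilde T:\widetilde T_\chi|\,\chi(1)\equiv\pm1\pmod p$.*

*Proof.* Let $G\le\widetilde G$ come from a regular embedding. The Gelfand–Graev character $\mathrm{Ind}_U^{\widetilde G}\xi$ is multiplicity-free. Up to sign, the duals of its constituents are the semisimple characters of $\widetilde G$. Their degrees are the $p'$-parts of the indices of semisimple centralizers in the dual group, so they are $\pm1$ modulo $p$. See [Ca, Chapter 8].

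For odd $p$, nontrivial unipotent characters have degree divisible by $p$, unless there is a factor $\mathsf G_2(3)$ or ${}^2\mathsf G_2(3)$ [Ma, Theorem 6.8]. By Jordan decomposition, the semisimple characters therefore exhaust $\mathrm{Irr}_{p'}(\widetilde G)$. As $\widetilde G/G$ is a $p'$-group, $\mathrm{Irr}_{p'}(G)$ consists of the constituents of their restrictions.

If $\rho$ is a constituent of $\mathrm{Ind}_U^{\widetilde G}\xi$, then $\langle\rho|_G,\mathrm{Ind}_U^G\xi\rangle=1$. So $\rho|_G$ is the multiplicity-free sum of a $\widetilde T$-orbit, and exactly one member of that orbit occurs in $\mathrm{Ind}_U^G\xi$. The lemma follows, because $\mathsf D$ is a signed permutation of irreducible characters that commutes with restriction to $G$ and with $\Sigma$. ∎

The next lemma is the step that gives control of Schur indices.

**Lemma 5.3.** *For $\chi\in\mathcal X_0$ there is a continuous action $s\mapsto a_s$ of $\Lambda_\chi$ on $V_\chi$ in which $a_s$ implements $s$. The same holds for $\psi\in\mathcal Y_0$, with an action $s\mapsto b_s$ of $\Lambda_\psi$ on $V_\psi$.*

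*Proof.* Let $\mathcal E$ be the group of pairs $(s,a)$, where $s\in\Lambda_\chi$ and $a$ implements $s$ on $V_\chi$. It is an extension of $\Lambda_\chi$ by $E^\times$, which we must split.

For a parabolic subgroup $R$ of $G$, let $U_R$ be its unipotent radical. Let $C^+$ be the external direct sum of the fixed spaces $V_\chi^{U_R}$, over all $R$ whose type is a subset of $I$ of even size. Define $C^-$ in the same way with odd size. These are $EG$-modules, and $C^+-C^-$ affords $\mathsf D\chi$.

The group $\mathcal E$ acts semilinearly on $C^\pm$. Since $\Lambda$ fixes $\xi$, it preserves the $\xi$-eigenspaces $W^\pm\subseteq C^\pm$ of $U$. By Lemma 5.2, $\dim W^+-\dim W^-=\pm1$. So $\mathcal E$ acts on the line
$$\det W^+\otimes(\det W^-)^*,$$
and a scalar $\lambda\in E^\times$ acts there as $\lambda^{\pm1}$. The stabilizer of a nonzero vector in this line is therefore a complement to $E^\times$.

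For continuity, write $V_\chi$ over a finite extension of $K$. A small enough open subgroup of $\mathcal G$, acting on coordinates, fixes the chosen vector and so lies in the complement.

For $\psi$, the group $\Lambda_\psi$ fixes $\xi_J$. Apply the same argument to the $\xi_J$-eigenspace of $V_\psi$, which is a line. ∎

**Proposition 5.4.** *$G$ has a Turull bimodule.*

*Proof.* Start from the link $X$ and the bijection $\chi\mapsto\chi'$ of Lemma 4.2. For $\chi\in\mathcal X_0$, let $\chi^*$ be the member of $\mathcal Y_0$ in the $\widetilde T$-orbit of $\chi'$. As $\widetilde T$ is abelian, $\widetilde T_\chi=\widetilde T_{\chi'}=\widetilde T_{\chi^*}$. So $\tau\chi\mapsto\tau\chi^*$, for $\tau\in\widetilde T$, is a well-defined bijection $\mathrm{Irr}_{p'}(G)\to\mathrm{Irr}_{p'}(B)$. By Lemmas 5.1 and 5.2, it is $\Sigma$-equivariant and preserves degrees up to sign modulo $p$.

By transport and (∗), it remains to construct a $\Sigma_\chi$-link between $\{\chi\}$ and $\{\chi^*\}$ for $\chi\in\mathcal X_0$. Let $(J,\nu)$ be the pair attached to both $\chi'$ and $\chi^*$. Since $\mathcal X_0$ is a $\Lambda$-stable transversal,
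$$\Sigma_\chi=c(U)\widetilde T_\chi\Lambda_\chi=c(B)\,\widetilde T_J\Lambda_\chi .$$
The group $\Lambda_\chi$ fixes $J$, and so normalizes $\widetilde T_J$.

By Lemma 5.1(2), each $\tau\in\widetilde T_J$ acts on $X_\chi=\mathrm{Hom}(V_{\chi'},V_\chi)$ as an endomorphism of right $EB$-modules. So it acts as $f\mapsto\alpha(\tau)f$, where $\alpha$ is a representation of $\widetilde T_J$ on $V_\chi$ and $\alpha(\tau)$ implements $\tau$. By (L3),
$$\alpha(c_h)=\nu(h)^{-1}h\qquad(h\in T_J).\tag{1}$$

Take $a_s$ and $b_s$ from Lemma 5.3 for $\chi$ and $\chi^*$. We claim that
$$a_s\,\alpha(\tau)\,a_s^{-1}=\alpha(s\tau s^{-1})\qquad(s\in\Lambda_\chi,\ \tau\in\widetilde T_J).\tag{2}$$
Choose any $b$ implementing $s$ on $V_{\chi'}$, and put $t(f)=a_sfb^{-1}$. Then $y\mapsto t\circ s^{-1}(y)\circ t^{-1}$ is a representation of $\Delta_\chi$ on $X_\chi$ with character $s\eta_\chi=\eta_\chi$. It agrees with the given representation on $G\times B$, which acts irreducibly. By Schur's lemma the two representations are equal. This proves (2).

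Now define operators on $\mathrm{Hom}(V_{\chi^*},V_\chi)$, for $h\in B$, $\tau\in\widetilde T_J$ and $s\in\Lambda_\chi$, by
$$h:f\mapsto hfh^{-1},\qquad\tau:f\mapsto\alpha(\tau)f,\qquad s:f\mapsto a_sfb_s^{-1}.$$
They satisfy (L2) for $c_h$, $\tau$ and $s$ respectively; for $\tau$ this uses Lemma 5.1(2). Together with (2), this shows that they define an action of $B\rtimes(\widetilde T_J\rtimes\Lambda_\chi)$.

Since $c(U)\cap\Gamma_0=1$ and $\widetilde T\cap\Lambda=1$, the kernel of the map from this group onto $\Sigma_\chi$ is $\{(h,c_h^{-1}):h\in T_J\}$. It acts trivially, by (1) and Lemma 5.1(1). We obtain a continuous action of $\Sigma_\chi$ satisfying (L2) and (L3). ∎

*Remark.* A table of exceptions in the arXiv version of [Ru] includes the split groups $\mathsf D_n(2)$, so we note that this section treats them directly. For them $\widetilde T=1$, and Lemmas 5.1–5.3 hold unchanged. Steinberg's map labels the semisimple characters by $\mathbb F_2^n$, compatibly with graph automorphisms. These characters are $\mathcal G$-fixed, since squaring fixes each label. This gives an equivariant bijection onto $\{\xi_J\}$, which is all that Proposition 5.4 needs when $\widetilde T=1$.

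## 6. Characteristic two and the two remaining groups

In the remaining cases we show that the $\Delta$-module $X$ of Lemma 4.2 has a $K$-form. Letting $\mathcal G$ act on coefficients then gives a $\Sigma$-link. Since $p\le3$, this is a Turull bimodule by (∗).

Write $m(\cdot)$ for the Schur index over $K$. It divides $p-1$ if $p$ is odd, and it divides $2$ if $p=2$ [Ya]. So here it is always $1$ or $2$.

Fix $\chi$, and put $\eta=\eta_\chi$ and $\hat\eta=\mathrm{Ind}_{\Delta_\chi}^\Delta\eta$. The characters $\hat\eta$ are the irreducible constituents of $X$, so it suffices to prove $m(\hat\eta)=1$.

Put $K_1=K(\eta)=K(\chi)=K(\chi')$ and $K_0=K(\hat\eta)$. If $\Gamma_1\le\Gamma$ is the stabilizer of the $\mathcal G$-orbit of $\chi$, then $\Gamma_1/\Gamma_\chi\cong\mathrm{Gal}(K_1/K_0)$. Thus $r=[K_1:K_0]$ divides $|\mathrm{Out}(S)|$. We have
$$m(\hat\eta)\ \text{divides}\ r\,m(\eta),\qquad\text{and}\qquad m(\eta)=1\ \text{ if }\ m(\chi)=m(\chi')=1.\tag{3}$$
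The first statement holds because any field realizing $\eta$ realizes $\hat\eta$. The second holds because $\eta$ and its irreducible restriction to $G\times N$ have the same field of values, and hence the same simple algebra.

**The case $p=2$.** We first check that one of the following holds:

- (a) $K_1/K_0$ is unramified;
- (b) $r=2$, and $\Gamma_1\setminus\Gamma_\chi$ contains an involution.

If $S\ne\mathsf G_2(2)',{}^2\mathsf F_4(2)'$, then $P/P'$ is elementary abelian. Indeed, $P$ is generated by involutions for the untwisted groups and for $\mathsf B_2(2)'$, and [Ho, Lemma 7] covers the twisted groups. As $\chi'$ is a character of $N/P'$, the field $K_1$ is unramified over $K$.

For ${}^2\mathsf F_4(2)'$, all odd-degree characters are $\mathrm{Aut}(S)$-invariant ([At], [Jo]), so $r=1$. For $\mathsf G_2(2)'$, the group $\mathrm{Aut}(S)=S{:}2$ is a split extension. By Sylow's theorem $\Gamma$ contains an outer involution, so $r=1$ or (b) holds.

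In particular $K_1/K_0$ is cyclic. Choose $\gamma$ generating $\Gamma_1$ modulo $\Gamma_\chi$, with $\gamma^2=1$ in case (b). The degree $d=\eta(1)$ is odd, so $m(\eta)=1$.

Put $\Delta_1=\Delta_\chi\langle\gamma\rangle$, and let $\mathsf A=K_0\Delta_1e$ be the simple component belonging to $\mathrm{Ind}_{\Delta_\chi}^{\Delta_1}\eta$. Then
$$\mathsf A=\bigoplus_{i=0}^{r-1}R\gamma^i,\qquad R=K_0\Delta_\chi e\cong M_d(K_1).$$
Conjugation by $\gamma$ induces a generator $\sigma$ of $\mathrm{Gal}(K_1/K_0)$ on the centre of $R$. By the Skolem–Noether theorem, $\gamma e=wv$, where $w\in R^\times$ and $v$ acts on $M_d(K_1)$ by applying $\sigma$ to the entries. Then $u=v^r$ lies in $K_0^\times$, and $\mathsf A$ is Brauer equivalent to the cyclic algebra $(K_1/K_0,\sigma,u)$.

Taking determinants in $(\gamma e)^r=w\,\sigma(w)\cdots\sigma^{r-1}(w)\,u$ gives
$$\det(\gamma^re)=\mathrm N_{K_1/K_0}(\det w)\,u^d.$$
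The left side is thus a root of unity in $K_0$. In case (a) it is a norm, as all units are. In case (b) it equals $1$. So $u^d$ is a norm, and the Brauer class of $\mathsf A$ has order dividing $d$. Its order also divides $2$, so $\mathsf A$ is split. Hence $m(\hat\eta)=1$.

**The case $S={}^2\mathsf G_2(3)'\cong\mathrm{SL}_2(8)$, $p=3$.** Here $r$ divides $3$. The $3'$-degree characters of $G$ have odd degree, except for the Steinberg character of $\mathrm{SL}_2(8)$, which is realizable over $\mathbb Q$. The group $N$ is dihedral. So $m(\chi)=m(\chi')=1$, and (3) gives $m(\hat\eta)=1$.

**The case $S=\mathsf G_2(3)$, $p=3$.** We use the character table in [At]. The irrational $3'$-degree characters have degrees $64,64,448,448$. The last two have field $\mathbb Q(\sqrt{13})\subset\mathbb Q_3$. The first two are $\mathrm{Aut}(S)$-invariant. So $r=1$ for every $\chi$, and by (3) it suffices to show $m(\chi)=m(\chi')=1$.

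We have $N=U\rtimes T$ with $T\cong C_2\times C_2$, and $\chi'$ is induced from a linear character of a subgroup containing $U$. So $\chi'|_T$ is multiplicity-free, which gives $m(\chi')=1$.

Let $\xi$ be a linear character of $U$ that induces the Gelfand–Graev character. Some involution $t\in T$ inverts $\xi$, and $\mathrm{Ind}_U^{U\langle t\rangle}\xi$ factors through $\mathfrak S_3$. So $\mathrm{Ind}_U^G\xi$ is afforded by a $\mathbb QG$-module, and its dual is a difference of such characters. Each semisimple character occurs in that dual with multiplicity $\pm1$, and so has Schur index $1$.

The other $3'$-degree characters have degrees $14,64,64,91,91,104$. Those of degree $91$ have index $1$ because the degree is odd. The one of degree $104$ occurs once in a permutation character of degree $364$.

The characters of degrees $14$ and $64$ take the values $1$ and $-1$ on elements of order $13$. So they contain each nontrivial character of $C_{13}$ with multiplicity $1$ and $5$ respectively. Hence they occur with odd multiplicity, $3$ or $15$, in the module induced from a simple three-dimensional $\mathbb Q_3C_{13}$-module. Thus they too have index $1$.

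## 7. Proofs of Theorems A and C

**Proof of Theorem A.** By Sections 5 and 6, $S$ satisfies the inductive Turull condition. By Lemma 3.5, every perfect central extension $G$ of $S$ has a Turull bimodule. Proposition 2.3 gives (T1)–(T4).

Every defect group of $G$ is central or a Sylow $p$-subgroup. This follows from [Hu], and from the tables in [At] for the four derived groups. For a block of central defect, the blockwise form of Turull's conjecture is trivial. For a block of maximal defect, the height zero characters are those of $p'$-degree, so it follows from (T1)–(T3).

Now let $G$ be the universal covering group. For each non-central radical $p$-subgroup $R$, the condition of [Ch] concerns the height zero characters in blocks with defect group $R$. We take $N_G(R)$ as the local subgroup. If $R$ is not a Sylow subgroup, both character sets are empty, by the previous paragraph and Brauer's first main theorem.

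For $R=P$, the condition asks for an equivariant bijection that preserves central characters and is compatible with Brauer correspondence. It also asks for the relation $\ge_b$ for $G/W$ inside $(G/W)\rtimes\Gamma_{\chi^{\mathcal H}}$, where $W=Z(G)\cap\ker\chi$. Our bijection has the first three properties. The proof of (T4) uses only $X_\chi$ with its action of $\Sigma_\chi$, and $W$ acts trivially on both sides of $X_\chi$. So that proof applies verbatim to $G/W$. ∎

**Proof of Theorem C.** Let $\mathcal C$ be the class of groups in the statement. By Theorems A and B and Proposition 2.3, it suffices to show that a subgroup $H$ of $p'$-index in a group $G\in\mathcal C$ lies in $\mathcal C$. We use induction on $|G|$.

If $G$ has a proper nontrivial normal subgroup $L$, apply induction to $H\cap L\le L$ and $HL/L\le G/L$. So we may assume that $G$ is simple of Lie type in characteristic $p$ and that $H<G$.

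In the four derived groups, every proper subgroup of $p'$-index is solvable [At]. In all other cases, Tits' lemma [GLS, Theorem 2.6.7] places $H$ in a proper parabolic subgroup. That subgroup lies in $\mathcal C$, so induction applies. ∎

## References

[At] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, *Atlas of Finite Groups*, Oxford, 1985.

[Ca] R. W. Carter, *Finite Groups of Lie Type: Conjugacy Classes and Complex Characters*, Wiley, 1985.

[Ch] S. Chen, A reduction theorem for the Alperin–McKay–Navarro conjecture, arXiv:2609.33507.

[CS] M. Cabanes, B. Späth, The McKay conjecture on character degrees, *Ann. of Math.* 203 (2026).

[Da] E. C. Dade, Endo-permutation modules over $p$-groups I, II, *Ann. of Math.* 107 and 108 (1978).

[GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.

[Ho] R. B. Howlett, On the degrees of Steinberg characters of Chevalley groups, *Math. Z.* 135 (1974).

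[Hu] J. E. Humphreys, Defect groups for finite groups of Lie type, *Math. Z.* 119 (1971).

[IMN] I. M. Isaacs, G. Malle, G. Navarro, A reduction theorem for the McKay conjecture, *Invent. Math.* 170 (2007).

[Jo] B. Johansson, On the inductive McKay–Navarro condition for finite groups of Lie type in their defining characteristic, *J. Algebra* 610 (2022).

[KL] R. Kessar, M. Linckelmann, Descent of equivalences and character bijections, in *Geometric and Topological Aspects of the Representation Theory of Finite Groups*, Springer, 2018.

[Ma] G. Malle, Height 0 characters of finite groups of Lie type, *Represent. Theory* 11 (2007).

[Mc] A. Marcus, *Representation Theory of Group Graded Algebras*, Nova Science, 1999.

[N98] G. Navarro, *Characters and Blocks of Finite Groups*, Cambridge, 1998.

[N04] G. Navarro, The McKay conjecture and Galois automorphisms, *Ann. of Math.* 160 (2004).

[N18] G. Navarro, *Character Theory and the McKay Conjecture*, Cambridge, 2018.

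[NS] G. Navarro, B. Späth, On Brauer's height zero conjecture, *J. Eur. Math. Soc.* 16 (2014).

[NSV] G. Navarro, B. Späth, C. Vallejo, A reduction theorem for the Galois–McKay conjecture, *Trans. Amer. Math. Soc.* 373 (2020).

[Ro] D. Rossi, The McKay conjecture and central isomorphic character triples, *J. Algebra* 618 (2023).

[RS] L. Ruhstorfer, A. A. Schaeffer Fry, The McKay–Navarro conjecture for the prime 2, arXiv:2211.14237.

[Ru] L. Ruhstorfer, The Navarro refinement of the McKay conjecture for finite groups of Lie type in defining characteristic, *J. Algebra* 582 (2021); arXiv:1703.09006.

[S12] B. Späth, Inductive McKay condition in defining characteristic, *Bull. Lond. Math. Soc.* 44 (2012).

[S13] B. Späth, A reduction theorem for the Alperin–McKay conjecture, *J. Reine Angew. Math.* 680 (2013).

[T1] A. Turull, Strengthening the McKay conjecture to include local fields and local Schur indices, *J. Algebra* 319 (2008).

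[T2] A. Turull, Above the Glauberman correspondence, *Adv. Math.* 217 (2008).

[T3] A. Turull, The strengthened Alperin–McKay conjecture for $p$-solvable groups, *J. Algebra* 394 (2013).

[Th] J. Thévenaz, *$G$-Algebras and Modular Representation Theory*, Oxford, 1995.

[Ya] T. Yamada, *The Schur Subgroup of the Brauer Group*, Lecture Notes in Math. 397, Springer, 1974.
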